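\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{requirement}{Requirement}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}

\def\1{\mathbf{1}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\HH{\mathbf{H}}
\def\D{\mathcal{D}}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\dpt}{dp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Strong convergence for Fuchsian groups and free products]{Strong convergence of random representations of free products of finite and Fuchsian groups}
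\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-amenable free product of finitely many finite groups and finitely generated Fuchsian groups, a single factor being allowed, and let $\phi_N\in\hom(\Gamma,\Sym(N))$ be uniformly random. We prove that $\rho\circ\phi_N$ converges strongly to the regular representation of $\Gamma$, simultaneously for all irreducible representations $\rho$ of $\Sym(N)$ with $1<\dim\rho\le\exp(N^\alpha)$. This extends the theorems of Barbieri--Jezernik on free products of finite groups and of Magee--Puder--van Handel on surface groups, which concern the standard representation, and the theorem of Cassidy on free groups. For cocompact groups with torsion, such as triangle groups, the result is new already for the standard representation. The main ingredient is a decay estimate for expected characters, which we derive from a Gauss--Bonnet inequality.
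\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral gaps of random covers}

A homomorphism $\phi\colon\Gamma\to\Sym(N)$ from a finitely generated group defines a Schreier graph on $[N]=\{1,\dots,N\}$, and an $N$-sheeted cover of any graph or orbifold with fundamental group $\Gamma$. The spectrum of the universal cover limits the spectral gap that such objects can have for large $N$, and one expects a random $\phi$ to reach this limit. The model result is Friedman's theorem that random regular graphs are almost Ramanujan \cite{Fr}.

Strong convergence expresses this expectation for all operators at once. Let $\lambda$ be the left regular representation of $\Gamma$. Random unitary representations $\pi_N$ \emph{converge strongly} to $\lambda$ if $\norm{\pi_N(x)}\to\norm{\lambda(x)}$ in probability for every $x\in\C[\Gamma]$. Throughout, $\phi_N$ is a uniformly random element of $\hom(\Gamma,\Sym(N))$, and we study $\pi_N=\rho\circ\phi_N$ for irreducible representations $\rho$ of $\Sym(N)$. The standard representation $\rho=\std$, of dimension $N-1$, governs the action on points. Larger representations govern the actions on tuples.

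\subsection{The polynomial method}

The polynomial method of Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV} derives strong convergence from two inputs. One is an expansion of expected traces in negative powers of $N$. The other is a growth bound, called temperedness, for the first coefficients of that expansion.

\subsubsection*{The known range}
For free groups, strong convergence of $\std\circ\phi_N$ is due to Bordenave and Collins \cite{BC}. Cassidy \cite{Ca1}, building on work of Magee and de la Salle \cite{MdlS}, extended it to representations of dimension up to $\exp(N^\alpha)$. For $\rho=\std$, Magee, Puder, and van Handel \cite{MPvH} treated closed orientable surface groups, and Barbieri and Jezernik \cite{BJ} treated free products of finite groups. These two results rest on the fixed-point asymptotics of Magee--Puder \cite{MP} and Puder--Zimhoni \cite{PZ}. We know of no such asymptotics for cocompact Fuchsian groups with torsion, and of no result for larger $\rho$ in the settings of \cite{MPvH,BJ}.

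Some restriction on $\Gamma$ is necessary, even among virtually free groups without finite normal subgroups.

\begin{example*}
Let $\Gamma=(\Z\times C_2)*\Z$, and let $s$ generate $C_2$. Every conjugacy class of $\Sym(N)$ contains the first entry of exactly $N!$ commuting pairs. Hence the number of $2$-cycles of $\phi_N(s)$ is uniform on $\{0,\dots,\lfloor N/2\rfloor\}$. The reduced $C^*$-algebra of $\Gamma$ has a unique trace \cite{dlH2}, so strong convergence of $\std\circ\phi_N$ would force $\fix\phi_N(s)=o(N)$ in probability. It therefore fails.
\end{example*}

\subsection{Free products of finite and Fuchsian groups}

From now on,
\begin{equation}\label{eq:Gamma}
\Gamma=\Gamma_1*\cdots*\Gamma_m\qquad(m\ge1),
\end{equation}
where each factor is finite, infinite cyclic, or a cocompact lattice in $\PSL_2(\mathbf R)$. A finitely generated Fuchsian group that is not cocompact is a free product of cyclic groups, so all finitely generated Fuchsian groups are included.

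\begin{theorem}[strong convergence]\label{thm:main}
Let $\Gamma$ be as in \eqref{eq:Gamma}. There is $\alpha=\alpha(\Gamma)>0$ with the following property. Let $\mathcal R_N$ be the set of irreducible representations $\rho$ of $\Sym(N)$ with $1<\dim\rho\le\exp(N^\alpha)$. For every $x\in\C[\Gamma]$,
\begin{equation}\label{eq:upper}
\P\Big[\max_{\rho\in\mathcal R_N}\norm{\rho(\phi_N(x))}>\norm{\lambda(x)}+N^{-\alpha}\Big]=O_x(N^{-\alpha}).
\end{equation}
If $\Gamma$ is not amenable, then $\max_{\rho\in\mathcal R_N}\big|\norm{\rho(\phi_N(x))}-\norm{\lambda(x)}\big|\to0$ in probability.
\end{theorem}

The amenable groups of the form \eqref{eq:Gamma} are the finite groups, $\Z$ and $C_2*C_2$. For them the upper bound holds in every unitary representation.

For a partition $\beta\vdash N$, let $\rho_\beta$, $\chi_\beta$ and $d_\beta$ be the corresponding representation, character and dimension. The \emph{level} of $\beta$ is $N-\beta_1$, and we write $\nu[N]=(N-k,\nu)$ for $\nu\vdash k$. Call $\gamma\in\Gamma$ \emph{exceptional} if it is a proper power or a product of two involutions. In particular, elements of finite order are exceptional.

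\begin{theorem}[decay of expected characters]\label{thm:decay}
There is $c=c(\Gamma)>0$ such that for every non-exceptional $\gamma\in\Gamma$ and every $\nu\vdash k\ge1$,
\[
\E\,\chi_{\nu[N]}(\phi_N(\gamma))=O_{\gamma,k}(N^{-ck}).
\]
For exceptional $\gamma$ of infinite order, the expectation is $O_{\gamma,k}(1)$.
\end{theorem}

For $k=1$ this says that a non-exceptional element has $1+O(N^{-c})$ fixed points on average. Both theorems also hold after prescribing the actions of the finite subgroups, provided the prescribed type is admissible in the sense defined below.

\begin{example*}
Let $\Gamma=C_2*C_3=\langle a\rangle*\langle b\rangle$. Then $\norm{\lambda(a+b+b^2)}=\frac12(1+\sqrt{13+8\sqrt2})$, and \cite{BJ} shows that this is the limit of the largest nontrivial eigenvalue, in absolute value, of the random cubic Schreier graph on $[N]$. By Theorem~\ref{thm:main}, the same holds for the Schreier graphs on $k$-tuples of distinct points, simultaneously for all $k\le N^\alpha/\log N$.
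\end{example*}

\begin{example*}
Let $\Gamma$ be a cocompact Fuchsian group, for instance the $(2,3,7)$ triangle group, and consider the random cover of $\HH^2/\Gamma$ given by $\phi_N$. On the orthogonal complement of the functions lifted from the base, the heat operator at time one has the form $\sum_\gamma K_\gamma\otimes\std(\phi_N(\gamma))$, with fixed compact operators $K_\gamma$ of summable norms. The same sum with $\lambda(\gamma)$ is the heat operator of $\HH^2$, of norm $e^{-1/4}$. Strong convergence passes to matrix coefficients, so, as in \cite{HM,MPvH}, all new Laplace eigenvalues are at least $\frac14-o(1)$ with high probability. For the $(2,3,7)$ group and $84\mid N$, we may also condition the cover to have no cone points. It is then a random closed surface tiled by equilateral triangles, seven at each vertex.
\end{example*}

\subsection{Methods}

\subsubsection*{The polynomial method at a fixed type}
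Each cocompact factor has a standard presentation with generators $a_1,b_1,\dots,a_g,b_g,s_1,\dots,s_l$ and relations $s_j^{m_j}=1$ and $r=1$, where
\[
r=[a_1,b_1]\cdots[a_g,b_g]\,s_1\cdots s_l,\qquad \eta:=2-2g-\sum_j(1-1/m_j)<0.
\]
Omitting the relators $r$ from $\Gamma$ gives a group $\Lambda$, which is a free product of a free group and finite groups $G$. Let $\mu$ be the least common multiple of the orders of these $G$. Word length $|\cdot|$ refers to the free generators and the elements of the groups $G$. For $x\in\C[\Gamma]$, let $|x|$ be the largest word length in its support.

The \emph{type} of $\psi\colon\Lambda\to\Sym(N)$ is the vector $t=(t_H)$, where $t_H$ counts the $G$-orbits isomorphic to $G/H$. Here $G$ runs over the finite factors of $\Lambda$, and $H$ over the nontrivial subgroups of $G$ up to conjugacy. Fix $B\ge1$. The type of $\psi$ is \emph{admissible} if every $\psi(r)$ is even and $t_H\le BN^{1/|H|}$ for all $H$. Both conditions depend only on $N$ and $t$. For large $B$, the type of $\phi_N$ is admissible with overwhelming probability (Proposition~\ref{prop:type}).

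The expansion in \cite{BJ} averages over types, which calls for uniform saddle-point asymptotics. We instead condition on the type and treat it as an additional variable. An admissible type gives an \emph{admissible point}
\[
z=N^{-1/\mu},\qquad y=\big(t_HN^{-1/|H|}\big)_H .
\]
Let $\E_t$ denote expectation over a uniform $\psi\in\hom(\Lambda,\Sym(N))$ of type $t$. For $\nu\vdash k$ and $x\in\C[\Gamma]$, put
\[
\D=\prod_r\frac{N!}{2}\,\1[\psi(r)=1],\qquad F_\nu(x)=N^{-k}\,\E_t\big[\D\,\chi_{\nu[N]}(\psi(x))\big].
\]
Thus $N^kF_\nu(x)/\E_t\D$ is the expectation of $\chi_{\nu[N]}(\phi_N(x))$ conditioned on the type.

\begin{requirement}\label{req:1}
We have $\E_t\D\to1$ uniformly over admissible types. For each $n\ge1$ there is a product $Q_n(z)$ of $O(n)$ factors $1-jz^\mu$, with $0\le j\le O(n)$, for which the following holds. Whenever $\nu\vdash k\ge1$ and $k(|\gamma|+1)\le n$, there is a polynomial $P(z,y)$ of degree $O(n)$ with
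\[
|Q_n(z)F_\nu(\gamma)-P(z,y)|\le N^{-n}
\]
at all admissible points with $N\ge Cn^2$. The constants depend only on $\Gamma$ and $B$.
\end{requirement}

For $n>j$, the coefficient of $z^j$ in $P/Q_n$ does not depend on $n$, as we check in Section~\ref{sec:poly}. Call it $u_j(\gamma)$, suppressing $\nu$ and $y$, and extend it linearly.

\begin{requirement}\label{req:2}
There is $c>0$ such that for all $\nu\vdash k\ge1$, all $j<\mu(1+c)k$, all $y$ with entries in $[0,B]$, and all self-adjoint $x$,
\[
\limsup_{p\to\infty}|u_j(x^p)|^{1/p}\le\norm{\lambda(x)}.
\]
\end{requirement}

\begin{theorem}\label{thm:criterion}
Requirements~\ref{req:1} and~\ref{req:2} imply \eqref{eq:upper} for $\phi_N$ conditioned on any admissible type, with constants that do not depend on the type.
\end{theorem}

\subsubsection*{Verifying Requirement~\ref{req:1}}
We expand $\D$ in irreducible characters and discard those of large level, as \cite{MPvH} does for surface groups. To control the error in the presence of torsion, we prove a character bound in the spirit of Liebeck--Shalev \cite{LS} and M\"uller--Schlage-Puchta \cite{MS}. What remains is an exact rational function of $N$ and $t$.

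\subsubsection*{Verifying Requirement~\ref{req:2}}
The main step is Theorem~\ref{thm:decay}. We triangulate the orbifolds so that the closed geodesic of $\gamma$ runs along edges, and expand the relation of every triangle in characters. Integration over the edges produces a sum over $2$-complexes $W$, each weighted by a power of $N$ proportional to $\chi(W)$. The Gauss--Bonnet formula gives $\chi(W)\le0$. Puncturing the surfaces where $W$ has few sheets, and using an unbordered word, improves this to $\chi(W)\le-ck$. It follows that the relevant $u_j$ live on exceptional elements, which random walks rarely visit.

Several ideas here have precedents. The cancellation of singletons in stable characters comes from \cite{Ca1}, and related diagram expansions appear in \cite{PS}. Cassidy \cite{Ca2} has revisited the fixed-point estimate of \cite{MP} by expanding the surface relation in stable characters. Face-by-face expansions are the spin networks of two-dimensional gauge theory; see \cite{Le,Da}. For free groups, the linear bound on $\chi(W)$ corresponds to the $w$-cycles theorem of Louder--Wilton \cite{LW} and Helfer--Wise.

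\begin{remark*}
One would like Theorem~\ref{thm:main} with no upper bound on $\dim\rho$. We do not prove this. It would show that random Cayley graphs of symmetric groups are optimal expanders, and to our knowledge it is open even for free groups. Our argument loses a factor $k^{O(k)}$ at level $k$, so it stops when $k$ is a small power of $N$.
\end{remark*}

\subsection{Reader's guide}

Section~\ref{sec:poly} proves Theorem~\ref{thm:criterion}. Section~\ref{sec:char} contains the character bounds, and Section~\ref{sec:exp} uses them to verify Requirement~\ref{req:1} and to locate the type of $\phi_N$. Section~\ref{sec:decay} is the geometric core of the paper. Section~\ref{sec:temp} verifies Requirement~\ref{req:2} and finishes the proofs. The letters $C$ and $c$ denote positive constants that depend only on $\Gamma$ and $B$ unless stated otherwise. They may change between occurrences, and $N$ is always assumed large.

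\section{From the requirements to norm bounds}\label{sec:poly}

Suppose that $N$ and all $t_H\le BN^{1/|H|}$ are multiples of $2\mu$. Then the number of free orbits of each $G$ is a positive even integer, so the type exists and is admissible. In particular, every point $(0,y)$ with $0\le y_H\le B$ is a limit of admissible points. Looking at the lowest nonzero coefficient gives the following principle.
\begin{itemize}
\item[$(*)$] Let $P$ be a Laurent polynomial in $z$ with coefficients polynomial in $y$, and let $Q(z)$ be a polynomial with $Q(0)=1$. If $P/Q=O(z^J)$ at admissible points, then the coefficient of $z^j$ in $P/Q$ vanishes for all $j<J$.
\end{itemize}
Applied to the difference of two approximants, this shows that $u_j$ is well defined.

\begin{lemma}\label{lem:markov}
Let $P(z,y)$ be a polynomial of degree at most $n$, and let $N_1\ge Cn^{2\mu}$. Suppose that $|P|\le1$ at all admissible points with $N\ge N_1$. Then $|P(z,y)|\le6$ for $0\le y_H\le B$ and all complex $z$ with $|z|\le N_1^{-1/\mu}/(2n^2)$.
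\end{lemma}
\begin{proof}
Rescale the box $0\le z\le N_1^{-1/\mu}$, $0\le y_H\le B$ to a unit cube. The admissible points described above form a $CN_1^{-1/\mu}$-net in it. Markov's inequality states that $\norm{f'}_\infty\le2n^2\norm f_\infty$ on $[0,1]$ for polynomials of degree at most $n$. Applying it in each variable gives $\sup|P|\le1+\frac12\sup|P|$ on the box. Applying it repeatedly in $z$ then gives $|\partial_z^jP(0,y)|\le2(2n^2N_1^{1/\mu})^j$. Now sum the Taylor series.
\end{proof}

Let $\norm x_*$ be the supremum of $\norm{\pi(x)}$ over all unitary representations $\pi$ of $\Gamma$.

\begin{proposition}[master inequality]\label{prop:master}
Assume Requirement~\ref{req:1}. Let $\norm x_*\le1$, $\nu\vdash k\ge1$, $J\ge1$ and $n=k(|x|+1)+J$. Then $|u_j(x)|\le(Cn)^{CJ}$ for $j<J$. At all admissible points with $N\ge\max(C,2k)$,
\[
\Big|F_\nu(x)-\sum_{j<J}u_j(x)z^j\Big|\le(Cn)^{CJ}z^J.
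\]
\end{proposition}
\begin{proof}
The element $x$ has at most $C^{|x|}$ nonzero coefficients, each of modulus at most $\norm{\lambda(x)}\le1$. By linearity there is a polynomial $P$ of degree $O(n)$ with $|Q_nF_\nu(x)-P|\le z^J$ for $N\ge Cn^2$. Since $d_{\nu[N]}\le N^k$, we have $|F_\nu(x)|\le\E_t\D\le2$. So $|P|\le3$ at these points. By Lemma~\ref{lem:markov}, there is $R=(Cn)^{-C}$ such that $|P|\le18$ and $|Q_n|\ge\frac12$ on the disc $|z|\le R$. Cauchy's estimates give $|u_j(x)|\le36R^{-j}$, and they give the second claim for $z\le R/2$. For $z>R/2$, the left side is at most $2+36\sum_{j<J}(z/R)^j\le C(4z/R)^J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
After passing to $x^*x$, rescaling, and decreasing $\alpha$ at the end, we may assume that $x$ is self-adjoint with $\norm x_*\le1$. Fix $\nu\vdash k$ and $0<\eps<1$. Put $J=\lceil\mu(1+c)k\rceil$, with $c$ from Requirement~\ref{req:2}.

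Expand a smooth function $h$ on $[-1,1]$ in Chebyshev polynomials as $h=\sum_\ell h_\ell T_\ell$. Apply Proposition~\ref{prop:master} to each $T_\ell(x)$. It shows that $h\mapsto u_j(h(x)):=\sum_\ell h_\ell u_j(T_\ell(x))$ is a compactly supported distribution for $j<J$, and that
\begin{equation}\label{eq:smooth}
\Big|F_\nu(h(x))-\sum_{j<J}u_j(h(x))z^j\Big|\le z^J\sum_\ell|h_\ell|\big(C_xk(\ell+1)\big)^{CJ}.
\end{equation}
A compactly supported distribution $u$ is supported in $[-R,R]$ for $R=\limsup_p|u(s^p)|^{1/p}$ \cite[Lemma 4.9]{CGTV}. So all our distributions are supported in $[-\norm{\lambda(x)},\norm{\lambda(x)}]$.

Let $L=\lceil CJ\rceil+2$, with $C$ as in \eqref{eq:smooth}. Convolving an indicator function with $L$ bump functions of width comparable to $\eps/L$, we find a smooth $h\ge0$ such that
\begin{itemize}
\item $h(s)=0$ for $|s|\le\norm{\lambda(x)}+\eps/3$, and $h(s)=1$ for $|s|\ge\norm{\lambda(x)}+\eps$;
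\item $\norm{h^{(i)}}_\infty\le(CL/\eps)^i$ for $i\le L$.
\end{itemize}
By Fa\`a di Bruno's formula, the $L$-th derivative of $h(\cos\theta)$ is at most $(CL^2/\eps)^L$. Hence $|h_\ell|\le(CL^2/\eps)^L(\ell+1)^{-L}$. All $u_j(h(x))$ in \eqref{eq:smooth} vanish, and $N^kz^J\le N^{-ck}$. Therefore
\[
\P\big[\norm{\rho_{\nu[N]}(\phi_N(x))}\ge\norm{\lambda(x)}+\eps\ \big|\ t\big]\le2N^kF_\nu(h(x))\le\big((C_xk/\eps)^CN^{-c}\big)^k.
\]
Take $\eps=N^{-\alpha}$ with $2C\alpha\le c/2$. Summing over $1\le k\le N^\alpha$ and over the at most $2^k$ partitions of $k$ gives $O_x(N^{-c/2})$.

By Lemma~\ref{lem:dim} below, each $\rho\in\mathcal R_N$ is one of these $\rho_{\nu[N]}$, possibly tensored with $\sgn$. The character $\sgn\circ\phi_N$ lies in the finite set $\hom(\Gamma,\{\pm1\})$, and twisting $x$ by such a character does not change $\norm{\lambda(x)}$. Applying the bound to these finitely many twists completes the proof.
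\end{proof}

\section{Character bounds in the presence of torsion}\label{sec:char}

\subsection{Dimensions}
Let $\beta'$ be the transpose of $\beta\vdash N$, and let $\dpt\beta=N-\max(\beta_1,\beta_1')$. The following estimates are standard; compare \cite{LS}.

\begin{lemma}\label{lem:dim}
If $\nu\vdash k\le N/4$, then $\frac12\binom Nkd_\nu\le d_{\nu[N]}\le\binom Nkd_\nu$. If $\dpt\beta>N/4$, then $d_\beta\ge e^{cN}$. For fixed $s>0$, large $N$, and $1\le K\le\sqrt N$,
\[
\sum_{\dpt\beta\ge K}d_\beta^{-s}\le N^{-sK/4}.
\]
\end{lemma}
\begin{proof}
The hook formula gives $d_{\nu[N]}=\binom Nkd_\nu\prod_{j\le\nu_1}\big(1+\frac{\nu'_j}{N-k-j+1}\big)^{-1}$, and the product is at least $e^{-2k/N}$. Next let $\dpt\beta>N/4$ and $\beta_1\ge\beta_1'$. If $\beta_1\le N/8$, all hooks have length at most $N/4$, so $d_\beta\ge(4/e)^N$. Otherwise $\beta$ contains a diagram with first row $\beta_1$ and $j=\lfloor\beta_1/3\rfloor$ further cells, so $d_\beta\ge\frac124^j$.

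For $k\le N^{0.6}$, at most $2^k$ partitions have $\dpt\beta=k$, and they satisfy $d_\beta\ge\frac12N^{0.4k}$. There are at most $e^{3\sqrt N}$ others, and they satisfy $d_\beta\ge\exp(cN^{0.6})$. Summing gives the last claim.
\end{proof}

\subsection{Elements of finite order}

\begin{lemma}\label{lem:char}
Fix $m\ge2$ and $\eps>0$, and let $N$ be large. Let $\sigma\in\Sym(N)$ satisfy $\sigma^m=1$ and have $t_d$ cycles of length $d$. Then, for all $\beta\vdash N$,
\[
|\chi_\beta(\sigma)|\le N\,d_\beta^{1/m}\prod_{d\mid m,\ d<m}\big(1+\eps N^{-d/m}\log d_\beta\big)^{t_d}.
\]
\end{lemma}
\begin{proof}
We may assume that $\beta_1\ge\beta_1'$ and that $k=N-\beta_1\ge1$. Call a cycle \emph{short} if its length $d$ is less than $m$; then $d\le m/2$. Fomin and Lulov \cite{FL} proved that if $\sigma_0\in\Sym(n)$ has only $m$-cycles, then
\[
|\chi_\kappa(\sigma_0)|\le\frac{(n/m)!\,m^{n/m}}{(n!)^{1/m}}\,d_\kappa^{1/m}\qquad(\kappa\vdash n).
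\]
For $n\le N$ this is at most $Nd_\kappa^{1/m}$. Remove the short cycles one at a time by the Murnaghan--Nakayama rule. It then suffices to show, for each diagram $\kappa\subseteq\beta$ that is encountered, that
\begin{equation}\label{eq:step}
\sum_{\kappa^-}(d_{\kappa^-}/d_\kappa)^{1/m}\le1+\eps N^{-d/m}\log d_\beta,
\end{equation}
where $\kappa^-$ arises from $\kappa$ by removing a rim hook of length $d$. The branching rule gives $\sum d_{\kappa^-}\le d_\kappa$. A diagram with $n$ cells has at most $d\sqrt{2n}$ such hooks, since each contains a removable corner. Put $\theta=1-1/(4m)$.

Suppose that $k>N^\theta$. By H\"older's inequality, the left side of \eqref{eq:step} is $O(N^{1/2-1/(2m)})$. By Lemma~\ref{lem:dim}, $N^{-d/m}\log d_\beta\ge cN^{1/2-1/(4m)}$. So \eqref{eq:step} holds.

Suppose that $k\le N^\theta$ and that the short cycles cover at most $N/2$ points. Then $\kappa$ has at least $N/2$ cells, at most $k$ of them below the first row. One hook lies in the first row and contributes at most $1$. The others lie entirely below it, and for them Lemma~\ref{lem:dim} gives $d_{\kappa^-}/d_\kappa\le2(2k/N)^d$. They contribute $O(k^{1/2+d/m}N^{-d/m})=O(kN^{-d/m})$ in total. As $\log d_\beta\ge ck\log N$, again \eqref{eq:step} holds.

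In the remaining case, $k\le N^\theta$ and there are at least $N/m$ short cycles. The product in the statement is then at least $\exp\big(\frac N{2m}\min(1,\eps N^{-1/2}\log d_\beta)\big)$. This is at least $d_\beta$, because $\log d_\beta\le k\log N=o(N)$. So the claim is trivial.
\end{proof}

\subsection{The relator under conditioning}
A \emph{cylinder of size $n$} is an event that prescribes at most $n$ values $\psi(s)(i)$, where $s$ is a free generator of $\Lambda$ or lies in a finite factor. The restrictions of $\psi$ to the free generators and to the finite factors stay independent after conditioning on a cylinder.

\begin{proposition}\label{prop:tail}
Let $t$ be admissible, and let $\mathcal C$ be a cylinder of size $n$ and of positive probability. For $1\le n\le\sqrt N$, $0\le K\le\sqrt N$, and each relator $r$,
\[
\sum_{\dpt\beta\ge K}d_\beta\,\big|\E_t[\chi_\beta(\psi(r))\mid\mathcal C]\big|\le N^{Cn-cK}.
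\]
\end{proposition}
\begin{proof}
Write $\rho=\rho_\beta$ and $d=d_\beta$, and identify generators with their images. If $A\subseteq[N]$ omits $p$ points, then every constituent $\kappa$ of $\rho|_{\Sym(A)}$ has $d_\kappa\ge dN^{-p}$, by Frobenius reciprocity.

Consider a generator $s_j$, and condition further on its cycles through the prescribed points. It is then a fixed permutation times a uniform element $\sigma$ of a conjugacy class of some $\Sym(A)$, where $A$ omits at most $Cn$ points. On a constituent $\kappa$, the operator $\E\rho(\sigma)$ is the scalar $\chi_\kappa(\sigma)/d_\kappa$. Admissibility and Lemma~\ref{lem:char} give, for any fixed $\eps>0$,
\begin{equation}\label{eq:elliptic}
\norm{\E\rho(s_j)}\le N^{Cn}d^{-1+1/m_j+\eps}.
\end{equation}

Now consider a commutator $[a,b]$. We have $a=a_0h$, with $a_0$ fixed and $h$ uniform in some $\Sym(A)$, where $A$ omits at most $n$ points. Averaging over conjugation by $\rho(h)$ is the Hilbert--Schmidt projection onto the commutant of $\Sym(A)$. The restriction of $\rho$ has at most $N^n$ constituents, counted with multiplicity. So the commutant has an orthonormal basis of at most $N^{2n}$ normalized matrix units $E_i$, with $\norm{E_i}\le N^{n/2}d^{-1/2}$. Thus
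\[
\E\rho([a,b])=\sum_i\rho(a_0)E_i\rho(a_0)^{-1}\,\E\big[\langle\rho(b),E_i\rangle\,\rho(b)^{-1}\big].
\]
The law of $b$ has density at most $N^n$ with respect to the uniform measure. For the uniform measure, $\langle\rho(\cdot),E_i\rangle$ has $L^2$-norm $d^{-1/2}$. By Bessel's inequality, the last expectation has Hilbert--Schmidt norm at most $N^n/d$. Hence
\begin{equation}\label{eq:comm}
\norm{\E\rho([a,b])}_{\mathrm{HS}}\le N^{4n}d^{-3/2}.
\end{equation}

By independence, $\E\rho(r)$ is the product of these expectations, all of which are contractions. We bound $d\,|\Tr\E\rho(r)|$ up to a factor $N^{Cn}$. If $g=0$, then \eqref{eq:elliptic} gives $d^{\eta+l\eps}$. If $g=1$, then $l\ge1$, and \eqref{eq:elliptic} and \eqref{eq:comm} give $d\cdot d^{-3/2}\cdot d^{1/2}\cdot d^{-1/2+\eps}$. If $g\ge2$, then \eqref{eq:comm} gives $d^{-2}$. For small $\eps$ each bound is at most $d^{-c}$, and Lemma~\ref{lem:dim} finishes the proof.
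\end{proof}

\section{Expansion of expected characters}\label{sec:exp}

We use the existence of character polynomials \cite[Example I.7.14]{Mac}. For $\nu\vdash k$ and $N\ge2k$, the value $\chi_{\nu[N]}(\sigma)$ is a linear combination of products $\prod_i\fix(\sigma^{\ell_i})$ with $\sum\ell_i\le k$, and the coefficients do not depend on $N$. We also note that for an admissible type and any subgroup $H$ of a finite factor,
\begin{equation}\label{eq:fix}
\#\{\text{points fixed by }\psi(H)\}\le CN^{1/|H|}.
\end{equation}

\subsection{Truncation}
Put $\Delta_j=\sum_{\beta_1=N-j}d_\beta\chi_\beta$ and $D_K=\sum_{j\le K}\Delta_j$. Then $\sum_j\Delta_j(\sigma)=N!\,\1[\sigma=1]$.

\begin{lemma}\label{lem:trunc}
Let $t$ be admissible, $w\in\Lambda$ and $\nu\vdash k\ge0$. If $k(|w|+1)\le n$ and $1\le n,K<\sqrt N-1$, then
\[
\Big|\E_t\Big[\Big(\D-\prod_rD_K(\psi(r))\Big)\chi_{\nu[N]}(\psi(w))\Big]\Big|\le N^{Cn-cK}.
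\]
Moreover, $\E_t\D\to1$ uniformly over admissible types.
\end{lemma}
\begin{proof}
Transposition does not change character values at even permutations. So for even $\sigma$,
\[
\frac{N!}2\1[\sigma=1]=D_K(\sigma)+\frac12\sum_{\dpt\beta>K}d_\beta\chi_\beta(\sigma).
\]
Realize $\rho_{\nu[N]}$ inside the permutation representation on $[N]^k$, and follow a $k$-tuple through the letters of $w$. This writes $\chi_{\nu[N]}(\psi(w))$ as a combination of at most $N^n$ indicators of cylinders of size $n$, with coefficients of modulus at most $1$. On each cylinder the different $\psi(r)$ are independent. The first claim now follows from Proposition~\ref{prop:tail}.

Taking $k=0$ and a fixed large $K$, it remains to show that $\E_tD_K(\psi(r))\to1$. Schur's lemma gives
\begin{equation}\label{eq:frob}
d_\beta\,\E_t\chi_\beta(\psi(r))=d_\beta^{2-2g}\prod_j\frac{\chi_\beta(\psi(s_j))}{d_\beta}.
\end{equation}
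By \eqref{eq:fix}, $\fix\psi(s_j^\ell)\le CN^{\ell/m_j}$. So if $\beta$ has fixed level $i\ge1$, then $\chi_\beta(\psi(s_j))=O(N^{i/m_j})$, and \eqref{eq:frob} is $O(N^{i\eta})=o(1)$.
\end{proof}

\subsection{Rationality}

\begin{theorem}\label{thm:req1}
Requirement~\ref{req:1} holds.
\end{theorem}
\begin{proof}
Represent $\gamma$ by $w\in\Lambda$ of the same length. Choose $K=O(n)$ so that the error in Lemma~\ref{lem:trunc} is at most $N^{-n}$; this is allowed for $N\ge Cn^2$. The function $\prod_rD_K(\psi(r))\,\chi_{\nu[N]}(\psi(w))$ is a combination of products $\prod_i\fix\psi(w_i)$ with $\sum|w_i|=O(n)$. The coefficients are polynomials in $N$ of degree $O(n)$.

Such a product counts tuples of closed trajectories. Whenever a trajectory uses a letter of a finite factor $G$, adjoin the whole $G$-orbit. Sort the tuples by the isomorphism type of the resulting marked partial action of $\Lambda$. Suppose that it has $p$ points, that a free generator $s$ is defined at $p_s$ of them, and that $G$ is defined on a $G$-set $Y_G$ with $p_G$ points. All these numbers are $O(n)$. Writing $(N)_p$ for the falling factorial, the expected number of embeddings is
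\[
(N)_p\prod_s\frac1{(N)_{p_s}}\prod_G\frac{\#\{G\text{-embeddings }Y_G\to[N]\}}{(N)_{p_G}}.
\]
The number of $G$-embeddings is a constant times a product of falling factorials of the orbit counts. The number of free orbits is an affine function of $N$ and $t$. So each numerator is a polynomial in $(N,t)$ of degree $O(n)$.

Substitute $N=z^{-\mu}$ and $t_H=y_Hz^{-\mu/|H|}$, and let $Q_n$ be a common multiple of the denominators $(N)_q/N^q$ that can occur. We obtain the required estimate with $P$ a Laurent polynomial in $z$, all of whose exponents are $O(n)$ in absolute value. Since $|F_\nu(\gamma)|\le2$, principle $(*)$ shows that $P$ has no negative powers of $z$.
\end{proof}

\subsection{The type of a uniform homomorphism}

\begin{lemma}\label{lem:mgf}
Let $G$ be a finite group, and let $(t_H)$ be the type of a uniform element of $\hom(G,\Sym(N))$. For all $\omega_H\ge0$,
\[
\E\prod_H(1+\omega_H)^{t_H}\le\exp\Big(C_G\sum_H\omega_HN^{1/|H|}\Big).
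\]
\end{lemma}
\begin{proof}
Put $q=|G|$ and $A_N=|\hom(G,\Sym(N))|/N!$. The expected number of embeddings of a given $G$-set with $n$ points is $A_{N-n}/A_N$. A free orbit has at most $N$ embeddings, so $A_{N-q}/A_N\le N$. Using $q$ fixed points instead, we get $\E(t_G)_q\le N$. Jensen's inequality now gives $A_{N-1}/A_N=\E t_G\le q+N^{1/q}$. Hence $A_{N-n}/A_N\le(C_GN^{1/q})^n$. Applying this to the $G$-set with $j_H$ orbits $G/H$ gives $\E\prod_H(t_H)_{j_H}\le\prod_H(C_GN^{1/|H|})^{j_H}$. Expand the product in the statement binomially.
\end{proof}

\begin{proposition}\label{prop:type}
If $B$ is large enough in terms of $\Gamma$, then the type of $\phi_N$ is admissible with probability $1-O(\exp(-N^{1/\mu}))$.
\end{proposition}
\begin{proof}
Let $\psi$ be uniform in $\hom(\Lambda,\Sym(N))$, so that $\phi_N$ has the law of $\psi$ weighted by $\D$. In this proof $C$ does not depend on $B$ or $\eps$. By \eqref{eq:frob} and Lemma~\ref{lem:char}, for every type $t$,
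\[
N!\,\P[\psi(r)=1\mid t]\le N^C\sum_\beta d_\beta^{\eta}\prod_{j,d}\big(1+\eps N^{-d/m_j}\log d_\beta\big)^{t_{j,d}},
\]
where $t_{j,d}$ counts the cycles of $\psi(s_j)$ of length $d<m_j$. Multiply these bounds over $r$. For a fixed $H$, use $\1[t_H>BN^{1/|H|}]\le2^{t_H-BN^{1/|H|}}$ and Lemma~\ref{lem:mgf}. This gives
\[
\E\big[\D\,\1[t_H>BN^{1/|H|}]\big]\le N^C\exp\big((C-B\log2)N^{1/|H|}\big)\prod_r\sum_\beta d_\beta^{\eta+C\eps}.
\]
For small $\eps$ the sums are bounded, by Lemma~\ref{lem:dim}. For large $B$ the right side is then $O(\exp(-2N^{1/\mu}))$. The same bound holds for $\P[t_H>BN^{1/|H|}]$.

It remains to show that $\E\D\ge N^{-C}$. If $\psi(r)$ is odd, then some $\psi(s_j)$ has a cycle of even length. Replacing that cycle by fixed points makes $\psi(r)$ even, and this operation is at most $N^C$-to-one. So all $\psi(r)$ are even with probability at least $N^{-C}$. By the previous paragraph, the type is admissible with probability at least $N^{-C}$, and on that event $\E_t\D\ge\frac12$.
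\end{proof}

\section{Decay of expected characters}\label{sec:decay}

This section proves Theorem~\ref{thm:decay} at a fixed type.

\begin{theorem}\label{thm:decaytype}
Let $\gamma$ have infinite order and let $\nu\vdash k\ge1$. Uniformly over admissible types, $N^kF_\nu(\gamma)=O_{\gamma,k}(1)$. If $\gamma$ is not exceptional, then $N^kF_\nu(\gamma)=O_{\gamma,k}(N^{-ck})$.
\end{theorem}

In this section, constants implied by $O(\cdot)$ may depend on $\gamma$ and on all the levels involved. The constants $C$ and $c$ do not.

\subsection{Geodesics and diagrams}\label{sec:model}
We build an orbispace $X$ with fundamental group $\Gamma$, starting from a point $o$. For an infinite cyclic factor, attach a loop at $o$. For a finite factor, attach an edge whose far end has that factor as its local group. For a cocompact factor $\Gamma_i$, attach an edge leading to a nonsingular point of $\HH^2/\Gamma_i$. These loops and edges have length one and are called \emph{bridges}.

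The universal cover $\widetilde X$ is a tree of hyperbolic planes and segments. It is a proper $\mathrm{CAT}(-1)$ space on which $\Gamma$ acts properly and cocompactly. A nontrivial element of finite order fixes exactly one point. An element $\gamma$ of infinite order translates along a unique axis. The stabilizer of the axis acts faithfully on it, so it is infinite cyclic or infinite dihedral. Hence $\gamma$ is non-exceptional exactly when this stabilizer is $\langle\gamma\rangle$.

Fix $\gamma$ of infinite order. Triangulate each orbifold by geodesic triangles, so that the cone points and the end of the bridge are vertices and the image of the axis runs along edges. The $1$-skeleton $\Theta$ of $X$ is then a graph of groups with trivial edge groups. Its nontrivial vertex groups are the finite factors of $\Lambda$. A closed path in $\Theta$ is a cyclic sequence $e_1g_1e_2g_2\cdots$ of oriented edges and elements of the intermediate vertex groups. One period of the axis gives a closed path $w$, and each triangle $f$ gives a closed path $\partial f$. A \emph{position} of a path is an occurrence of an edge in it.

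The group $\Gamma$ is residually finite and has finitely many conjugacy classes of finite subgroups. So we may fix, independently of $\gamma$, a torsion-free normal subgroup $\Gamma_0$ of finite index $M$. The cover $\widehat X=\widetilde X/\Gamma_0$ consists of closed triangulated hyperbolic surfaces and bridges. Pulling $w$ back to $\widehat X$ gives closed geodesics $w_1,\dots,w_s$.

A \emph{diagram of degree $k$} is a $2$-complex $W$ obtained as follows. Take a $k$-fold cover of each circle $w_i$, not necessarily connected, and finitely many copies of triangles of $\widehat X$. Then identify some edges lying over the same edge of $\widehat X$, subject to two rules.
\begin{itemize}
\item[(D1)] Every edge is identified with at least one other edge.
\item[(D2)] No two identified edges lie over the same position of some $w_i$, or over the same side of the same triangle.
\end{itemize}
We call the images in $W$ of the covers of the $w_i$ the \emph{circles} of $W$. Theorem~\ref{thm:decaytype} follows at once from the next three statements.

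\begin{proposition}\label{prop:diagram}
Let $b\in\mathbf R$. If every diagram $W$ of degree $k$ has $\chi(W)\le-Mb$, then $N^kF_\nu(\gamma)=O(N^{-b})$.
\end{proposition}

\begin{proposition}\label{prop:GB}
Every diagram satisfies $\chi(W)\le-\Area(W)/2\pi\le0$.
\end{proposition}

\begin{proposition}\label{prop:gap}
If $\gamma$ is not exceptional, then every diagram of degree $k$ satisfies $\chi(W)\le-ck$.
\end{proposition}

\subsection{Projections onto a fixed level}
The span of the injective tuples in $\C^{[N]^k}$ is a representation of $\Sym(N)\times\Sym(k)$. By Pieri's rule, its part of level $k$ is $\bigoplus_{\nu\vdash k}\rho_{\nu[N]}\otimes\rho_\nu$. Let $\Pi$ be the orthogonal projection onto this part. Then $\Tr(\tau\Pi\sigma)=\sum_\nu\chi_\nu(\tau)\chi_{\nu[N]}(\sigma)$ for $\tau\in\Sym(k)$ and $\sigma\in\Sym(N)$. By orthogonality of characters,
\begin{equation}\label{eq:proj}
\chi_{\nu[N]}(\sigma)=\frac1{k!}\sum_\tau\chi_\nu(\tau)\Tr(\tau\Pi\sigma),\qquad \Delta_k(\sigma)=\Tr(\Pi'\sigma),
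\end{equation}
where $\Pi'=\frac1{k!}\sum_\tau\Tr(\tau\Pi)\,\tau\Pi$.

The entries $\Pi(I,J)$ and $\Pi'(I,J)$ vanish unless both tuples are injective. Functions of $k-1$ coordinates have level less than $k$. Therefore \emph{these entries sum to zero over any single coordinate of $I$ or $J$}. Let $\dist$ denote Hamming distance.

\begin{lemma}\label{lem:kernel}
We have $\Pi(I,J)=O(N^{-\dist(I,J)})$ and $\Pi'(I,J)=O(N^{k-\dist(I,J)})$.
\end{lemma}
\begin{proof}
Expanding the Jacobi--Trudi determinant along its first row gives $d_{\nu[N]}=\sum_j(-1)^j\binom N{k-j}d_{\nu/1^j}$. The function $\sum_\nu d_{\nu/1^j}\chi_\nu$ is the character induced from the sign of $\Sym(j)$. It vanishes at $\tau$ unless $\fix\tau\ge k-j$. Hence $\Tr(\tau\Pi)=O(N^{\fix\tau})$. Since $\Sym(N)$ is transitive on injective tuples, this proves the bound on $\Pi(I,J)$ when $J$ is a rearrangement of $I$.

In general, we induct on the number of entries of $J$ that do not occur in $I$. Suppose that $J_i$ is such an entry, and sum over the $i$-th coordinate of $J$. By invariance, at least $N-2k$ terms of this vanishing sum equal $\Pi(I,J)$. In each other nonzero term, $J_i$ is replaced by an entry of $I$, which lowers the distance by at most one. This proves the first bound. The second follows from it, because $\dist(I,J)\le k-\fix\tau+\dist(\tau I,J)$.
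\end{proof}

\subsection{Integration over the edges}

\begin{proof}[Proof of Proposition~\ref{prop:diagram}]
\emph{Step 1: one character for each triangle.}
Choose a root triangle in each orbifold. The function $F_\nu$ does not depend on the choice of standard presentations. So we may take $\Lambda$ to be the fundamental group of $X$ with the open root triangles removed, and the relators $r$ to be their boundaries. By Lemma~\ref{lem:trunc}, for a fixed large $K$,
\begin{equation}\label{eq:trunc2}
N^kF_\nu(\gamma)=\E_t\Big[\chi_{\nu[N]}(\psi(w))\prod_rD_K(\psi(r))\Big]+O(N^{-b}).
\end{equation}

Fix actions of the vertex groups on $[N]$ that realize the type $t$. Assign independent uniform permutations $U_e$ to the edges of $\Theta$, with inverses on reversed edges. A path has holonomy $U(e_1g_1e_2\cdots)=U_{e_1}g_1U_{e_2}\cdots$. Choose a spanning tree in the dual graph of each triangulation. Revealing the edges crossed by it from the leaves towards the root, we see that the holonomies of the non-root triangles are independent and uniform. When they are all trivial, $U$ defines a homomorphism $\psi$ of type $t$. Every such $\psi$ arises equally often, since the remaining freedom is a choice of automorphisms of the fixed vertex actions.

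For each non-root triangle, insert the factor $N!\,\1[U(\partial f)=1]=\sum_j\Delta_j(U(\partial f))$. The expectation in \eqref{eq:trunc2} becomes
\[
\sum_{(k_f)}\E\Big[\chi_{\nu[N]}(U(w))\prod_f\Delta_{k_f}(U(\partial f))\Big],
\]
where $k_f\le K$ at the roots. Tensoring with $\C^N$ changes levels by at most one. So averaging over the edge between two adjacent triangles $f,f'$ gives zero unless $|k_f-k_{f'}|$ is at most $k$ times the length of $w$. The number of nonzero terms is thus $O(1)$. By \eqref{eq:proj}, it suffices to bound, for fixed $\tau$ and $(k_f)$,
\[
T=\E\Big[\Tr\big(\tau\Pi\,U(w)\big)\prod_f\Tr\big(\Pi'\,U(\partial f)\big)\Big].
\]

\emph{Step 2: integration.}
Each projection $\Pi$ commutes with $\Sym(N)$, so we may insert it between all consecutive edges of its path. Consider the $k$-fold cover of $w$ with monodromy $\tau$, together with $k_f$ copies of each $\partial f$. Call their edges \emph{strands} and their vertices \emph{corners}. Writing out the traces gives a sum over labellings of the ends of all strands by elements of $[N]$. A strand over $e$ requires $U_e$ to carry one of its labels to the other. The corners between two consecutive positions jointly contribute an entry $\Pi(I,gJ)$, or, once for each triangle, an entry $\Pi'(I,gJ)$.

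For a uniform permutation $U$ and tuples $i,j$, the probability that $Ui=j$ is $1/(N)_{|\pi|}$ if both tuples have the same partition $\pi$ into equal entries. Otherwise it is zero. Let $\delta_\pi(i)$ indicate that $i$ is constant on the blocks of $\pi$. M\"obius inversion gives
\[
\P[Ui=j]=\sum_{\pi^-,\pi^+}\mathrm{Wg}(\pi^-,\pi^+)\,\delta_{\pi^-}(i)\,\delta_{\pi^+}(j),\qquad \mathrm{Wg}(\pi^-,\pi^+)=O\big(N^{-|\pi^-\wedge\pi^+|}\big),
\]
where $\wedge$ denotes the common refinement. Thus $T$ is a sum of $O(1)$ terms, indexed by a pair of partitions $\pi_e^\pm$ of the strands over each edge $e$, one for each end. In each term we sum freely over one label for each block.

If a block is a singleton, its label occurs in just one coordinate of one factor $\Pi$ or $\Pi'$, so the term vanishes. If a block contains two strands over the same position, the term vanishes by injectivity. Fix a term in which neither happens.

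\emph{Step 3: counting labellings.}
By Lemma~\ref{lem:kernel},
\[
|\Pi(I,gJ)|\le O(1)\prod_i\big(\1[I_i=gJ_i]+N^{-1}\big).
\]
The same bound holds for $\Pi'$ with an extra factor $N^{k_f}$. Expanding these products declares each corner either \emph{intact}, in which case it imposes an equation, or \emph{broken}, in which case it costs $N^{-1}$. Let $\mathcal L$ be the graph whose nodes are the blocks and whose arcs are the intact corners. A component of $\mathcal L$ lies over one vertex of $\Theta$. The products of the elements $g$ around its cycles generate a subgroup $H$ of the vertex group. By \eqref{eq:fix}, the component has $O(N^{1/|H|})$ labellings.

Now lift everything to $\widehat X$. Each strand, corner, block and triangle has $M$ lifts. A component with group $H$ lifts to $M/|H|$ components, because $H$ embeds in $\Gamma/\Gamma_0$. So the contribution is $O(N^{E/M})$, where, counting in $\widehat X$,
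\[
E=\#\{\text{components}\}-\#\{\text{broken corners}\}-\sum_e|\pi_e^-\wedge\pi_e^+|+\#\{\text{copies of triangles}\}.
\]
Making a broken corner intact lowers the number of components by at most one, so it does not decrease $E$. Replacing $\pi_e^-$ by $\pi_e^+$ does not decrease $E$ either. Indeed, refining $\pi_e^-$ to $\pi_e^-\wedge\pi_e^+$ loses no components, and then coarsening to $\pi_e^+$ takes $|\pi_e^-\wedge\pi_e^+|-|\pi_e^+|$ mergers. After all these changes, $E$ is the Euler characteristic of the complex $W$ obtained by identifying the strands in each block of each $\pi_e^+$. By Step~2, $W$ satisfies (D1) and (D2).
\end{proof}

\subsection{The Gauss--Bonnet inequality}

\begin{proof}[Proof of Proposition~\ref{prop:GB}]
Give each triangle of $W$ its hyperbolic metric. Its angles $\theta$ satisfy $1-\sum(\pi-\theta)/2\pi=-\Area/2\pi$. Therefore
\[
\chi(W)=-\frac{\Area(W)}{2\pi}+\sum_v\kappa(v),\qquad\kappa(v)=1-\frac{\deg v}2+\sum_{\theta\text{ at }v}\frac{\pi-\theta}{2\pi}.
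\]
The link of $v$ has a node for each half-edge at $v$ and an arc of length $\theta$ for each angle. By (D2), it maps locally injectively to the link in $\widehat X$. The latter consists of isolated points and at most one circle, of length $2\pi$. So each component of the link of $v$ is a cycle of length $\ell\ge2\pi$ or a path of length $\ell\ge0$. A cycle contributes $-\ell/2\pi\le-1$ to $\kappa(v)$, and a path contributes $-\frac12-\ell/2\pi$.

Hence $\kappa(v)\le0$, except possibly when the link is a single path. In that case, an end of the path is a half-edge lying in at most one triangle. By (D1), a circle of $W$ runs along it. This circle is geodesic, so it leaves $v$ by a half-edge at angular distance at least $\pi$ in $\widehat X$. The path therefore has length at least $\pi$, and again $\kappa(v)\le0$.
\end{proof}

\subsection{A bound linear in the degree}
We need two facts about words \cite{Lo}. First, two periodic sequences with periods $L$ and $L'$ that agree on $L+L'$ consecutive terms are equal (Fine--Wilf). Second, a word that is not a proper power has an \emph{unbordered} rotation, meaning that no nonempty proper prefix of it is also a suffix. The lexicographically least rotation has this property.

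\begin{proof}[Proof of Proposition~\ref{prop:gap}]
\emph{Step 1: puncturing the surfaces.}
In each surface $\Sigma\subseteq\widehat X$, choose a point $p$ inside a triangle that has the fewest copies in $W$. The area of $\Sigma$ is at least $4\pi$. So by Proposition~\ref{prop:GB}, the total number $n$ of preimages in $W$ of these points satisfies
\[
n\le\Area(W)/4\pi\le|\chi(W)|/2.
\]
Cut $\Sigma$ into convex polygons along disjoint geodesic loops based at $p$, for example by the Delaunay decomposition. The number of loops is bounded in terms of the genus. For almost every choice of $p$, the loops miss all vertices of $\widehat X$ and cross the edges transversally.

Let $X'$ be the graph dual to these loops and to the midpoints of the bridges. It is homotopy equivalent to $\widehat X$ with the points $p$ removed. Each $w_i$ gives a closed path $w_i'$ in $X'$. This path is cyclically reduced, because a geodesic cannot leave a convex polygon by the side or bridge through which it entered.

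The $w_i$ represent generators of the stabilizers in $\Gamma_0$ of translates of the axis of $\gamma$. Since the stabilizer of that axis in $\Gamma$ is $\langle\gamma\rangle$, these translates lie in distinct $\Gamma_0$-orbits. So the $w_i$ are not proper powers in $\Gamma_0$, and no two are conjugate up to inversion. The same then holds for the $w_i'$ in the free group $\pi_1(X')$, which maps onto $\Gamma_0$. In a free group no nontrivial element is conjugate to its inverse. Let $L$ be the largest length of a $w_i'$. By Fine--Wilf:
\begin{itemize}
\item[$(**)$] Words of length $2L$ read along the $w_i'$ from two distinct positions, in any directions, are different.
\end{itemize}

\emph{Step 2: the dual graph of the diagram.}
Let $W^\circ$ be $W$ without the preimages of the points $p$. A \emph{wall} is a component of the preimage in $W^\circ$ of a loop or of the midpoint of a bridge. By (D2), each wall is a point or an interval and maps injectively to $\widehat X$. Let $Y\to X'$ be the dual graph, whose edges are the walls and whose vertices are the components of their complement in $W^\circ$.

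We claim that $H_2(W^\circ)=0$. Indeed, $W^\circ$ retracts onto $W$ with the punctured triangles removed. If a $2$-cycle in that complex involves some triangle, then it also involves a copy of each of its neighbours in $\Sigma$. It would thus involve a copy of the triangle containing $p$, which is impossible. Moreover, $\pi_1(W^\circ)\to\pi_1(Y)$ is onto on each component. Consequently
\[
\chi(Y)\ge\chi(W^\circ)=\chi(W)-n\ge-\tfrac32|\chi(W)|.
\]

Call a wall \emph{special} if it accumulates at a puncture, and \emph{ordinary} otherwise. There are at most $Cn$ special walls. Every ordinary wall is crossed at least twice by the circles of $W$. If it is a point, this is (D1). If it is an interval, each of its two ends lies on an edge contained in only one triangle, and by (D1) a circle runs along that edge. By (D2) and injectivity, distinct crossings of one wall lie over distinct positions of the $w_i'$.

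Every wall is crossed by a circle of $W$ or by a small loop around a puncture. These project to cyclically reduced paths in $X'$, so $Y$ has no vertex of valence one. A component of $W$ without circles has two triangles at every edge, so it contains a puncture. Hence $Y$ has no isolated vertices either.

Cut $Y$ at its vertices of valence at least three and at the ends of its special edges. This produces at most $3|\chi(Y)|+Cn\le C|\chi(W)|$ segments, and possibly some uncut cycles. A circle of $W$ that meets one of these pieces runs along all of it. Two circles' passages over distinct positions cross any ordinary edge. So by $(**)$ there are no uncut cycles, and every segment has length less than $2L$.

\emph{Step 3: a marked position.}
Take a path $w_i'$ of length $L$, rotate it to be unbordered, and mark its first position. The $k$ lifts of this position lie on $k$ distinct edges of $Y$. Suppose that two of them lie on one segment, point in the same direction, and are at distance $d$ with $0<d<L$. The $d$ edges starting at the first lift spell a prefix of $w_i'$. Read as the edges preceding the second lift, they spell a suffix of $w_i'$. This is impossible. So each segment carries at most two marked lifts in each direction, and $k\le C|\chi(W)|$. As $\chi(W)\le0$, the proof is complete.
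\end{proof}

\section{Temperedness of the low-order coefficients}\label{sec:temp}

Let $\mathcal E\subseteq\Gamma$ be the set of exceptional elements. We bound the mass that $x^p$ puts on $\mathcal E$. The argument follows the treatment of proper powers in \cite{MPvH}, which de la Salle extended to hyperbolic groups (see \cite[\S1.3]{MPvH}), and the treatment of torsion in \cite{BJ}.

\subsection{Exceptional elements}
Lift $o$ to $\widetilde X$, and put $\ell(\gamma)=d(o,\gamma o)$. This is comparable to word length.

\begin{lemma}\label{lem:tight}
Every $\gamma\in\mathcal E$ has a factorization $\gamma=\gamma_1\cdots\gamma_n$ with $\sum\ell(\gamma_i)\le\ell(\gamma)+C$ of one of the forms
\[
a\cdot g\cdot a^{-1},\qquad a\cdot b\cdot b\cdot b^{d-2}\cdot a^{-1},\qquad a\cdot b\cdot g\cdot b^{-1}\cdot b'\cdot g'\cdot b'^{-1}\cdot a^{-1}.
\]
Here $\ell(g),\ell(g')\le C$ and $2\le d\le C\ell(\gamma)$.
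\end{lemma}
\begin{proof}
Suppose that $\gamma\ne1$ fixes a point $v$. It moves every direction at $v$ by an angle of at least $2\pi/\mu$. So $\mathrm{CAT}(-1)$ comparison gives $\ell(\gamma)\ge2d(o,v)-C$. Choosing $a$ with $d(ao,v)\le C$ gives the first form.

Now let $\gamma$ have translation length $L$, and note that translation lengths in $\Gamma$ are at least $c$. Let $v$ be the projection of $o$ to the axis. Comparison with a hyperbolic quadrilateral with two right angles gives $\ell(\gamma)\ge2d(o,v)+L-C$. Choose $a$ with $d(ao,v)\le C$.

If $\gamma=\delta^d$, put $b=a^{-1}\delta a$. Then $\ell(b^j)\le jL/d+C$ for all $j\ge0$, which gives the second form. Otherwise the stabilizer of the axis is dihedral. Then $\gamma=\iota\iota'$, where the involutions $\iota,\iota'$ fix points of the axis on either side of $v$, at distances $s$ and $L/2-s$ from it. We can write $a^{-1}\iota a=bgb^{-1}$ and $a^{-1}\iota'a=b'g'b'^{-1}$ with $\ell(b)\le s+C$ and $\ell(b')\le L/2-s+C$. This gives the third form.
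\end{proof}

\subsection{Hitting probabilities}

\begin{lemma}\label{lem:hit}
Let $x_1,\dots,x_p\in\C[\Gamma]$ have nonnegative coefficients and satisfy $|x_i|\le R$. Then
\[
\sum_{\gamma\in\mathcal E}(x_1\cdots x_p)(\gamma)\le(2p)^{C_R}\prod_i\norm{\lambda(x_i)}.
\]
\end{lemma}
\begin{proof}
Consider a walk $1=h_0,h_1,\dots,h_p=\gamma\in\mathcal E$ whose $i$-th step lies in the support of $x_i$. Factor $\gamma$ as in Lemma~\ref{lem:tight}. We use two facts about Gromov hyperbolic spaces. A path of length $L$ passes within $O(\log(L+2))$ of every point of the geodesic joining its endpoints \cite[III.H.1.6]{BH}. If $d(u,v)+d(v,u')\le d(u,u')+E$, then $v$ is within $O(E+1)$ of the geodesic from $u$ to $u'$.

Apply these facts to the points $\gamma_1\cdots\gamma_io$ in turn, each time to the remaining part of the walk. We obtain times $0=p_0\le\dots\le p_n=p$ such that
\[
h_{p_i}=\gamma_1\cdots\gamma_i\,\xi_i,\qquad\ell(\xi_i)\le C_R\log(2p).
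\]
There are at most $(2p)^{C_R}$ choices for the form, the times, the $\xi_i$, and $d,g,g'$. Fix them, and put $y_i=x_{p_{i-1}+1}\cdots x_{p_i}$. The total weight of the corresponding walks is at most
\[
\sum\ \prod_{i=1}^ny_i\big(\xi_{i-1}^{-1}\gamma_i\xi_i\big),
\]
where the sum is over those of $a,b,b'$ that occur in the form. Bound the factors belonging to $g$, $g'$ and $b^{d-2}$ by $\norm{y_i}_\infty\le\norm{y_i}_2$. Each variable now occurs in exactly two factors. By Cauchy--Schwarz, the sum is at most $\prod_i\norm{y_i}_2\le\prod_i\norm{\lambda(x_i)}$.
\end{proof}

\subsection{Temperedness and the main theorems}

\begin{theorem}\label{thm:req2}
Requirement~\ref{req:2} holds.
\end{theorem}
\begin{proof}
Let $c\le1$ be as in Theorem~\ref{thm:decaytype}, and let $j<\mu(1+c)k$. For $\gamma\notin\mathcal E$ we have $F_\nu(\gamma)=O(z^{\mu(1+c)k})$, so $u_j(\gamma)=0$ by $(*)$. By Proposition~\ref{prop:master}, $|u_j(\gamma)|$ is bounded by a polynomial in $|\gamma|$. It therefore suffices to prove that
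\begin{equation}\label{eq:growth}
\limsup_{p\to\infty}\Big(\sum_{\gamma\in\mathcal E}|x^p(\gamma)|\Big)^{1/p}\le\norm{\lambda(x)}.
\end{equation}
We use the positivization argument of \cite{MdlS}. The group $\Gamma$ is hyperbolic, so it has the rapid decay property \cite{dlH1}: $\norm{\lambda(y)}\le C(1+|y|)^C\norm y_2$ for all $y\in\C[\Gamma]$. Let $y_n$ be obtained from $x^n$ by taking absolute values of the coefficients. Then
\[
\norm{\lambda(y_n)}\le C(1+n|x|)^C\norm{\lambda(x)}^n.
\]
For $p=nq+i$ with $0\le i<n$, the coefficients of $x^p$ are dominated by those of $y_n^qy_i$. By Lemma~\ref{lem:hit}, the left side of \eqref{eq:growth} is at most $\norm{\lambda(y_n)}^{1/n}$. Now let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:decay}]
Theorems~\ref{thm:criterion}, \ref{thm:req1} and~\ref{thm:req2} give \eqref{eq:upper} at each admissible type. Theorem~\ref{thm:decaytype} and $\E_t\D\to1$ give Theorem~\ref{thm:decay} at each admissible type. All these bounds are uniform in the type. Choose $B$ as in Proposition~\ref{prop:type} and average. The remaining types have probability smaller than any power of $N$, so both statements hold for $\phi_N$.

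Finally, let $\Gamma$ be non-amenable. Its reduced $C^*$-algebra is then simple \cite{dlH2}. Fix $x$ and $\eps>0$. We claim that there are a finite set $S\subseteq\C[\Gamma]$ and $\delta>0$ such that every nonzero unitary representation $\pi$ with $\norm{\pi(y)}\le\norm{\lambda(y)}+\delta$ for all $y\in S$ satisfies $\norm{\pi(x)}\ge\norm{\lambda(x)}-\eps$. Otherwise, an ultralimit of counterexamples would give a nonzero quotient of the reduced $C^*$-algebra in which $x$ has smaller norm, contrary to simplicity. Applying \eqref{eq:upper} to the elements of $S$ gives the lower bound for all $\rho\in\mathcal R_N$ at once, both unconditionally and at each admissible type.
\end{proof}

\end{document}
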